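# The coarse Baum–Connes conjecture fails for an aspherical manifold and holds for an expander

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension at least 4 we construct a closed aspherical manifold whose universal cover violates the coarse Baum–Connes conjecture. In the opposite direction, we construct an expander that satisfies the conjecture. We also construct an area-preserving Lipschitz action on the 2-torus, with spectral gap, whose warped cone satisfies it. This disproves the Druţu–Nowak conjecture for Lipschitz actions.

## 1. Introduction

The coarse Baum–Connes conjecture asserts that the assembly map
$$\mu\colon KX_*(X)\to K_*(C^*X),$$
from coarse K-homology to the K-theory of the Roe algebra, is an isomorphism for proper metric spaces $X$ of bounded geometry. Its motivating case is the universal cover of a closed aspherical manifold, or more generally a group with a finite classifying space. There it implies the Novikov conjecture by descent [R1].

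### Previous results

Yu proved the conjecture for bounded geometry spaces that coarsely embed in Hilbert space [Y3]. The known counterexamples of bounded geometry are of the following kinds.

- Surjectivity fails for certain expanders (Higson–Lafforgue–Skandalis [HLS]), including all those of large girth (Willett–Yu [WY]).
- It fails for certain sparse warped cones of free actions with spectral gap (Sawicki [Saw]), or of free strongly ergodic actions (Li–Vigolo–Zhang [LVZ]).
- It fails for the full warped cone of a free, strongly ergodic, smooth action of a group with property A (Kitsios–Schick–Vigolo [KSV]).
- A recent preprint [OA1] shows that injectivity fails for a coarse disjoint union of finite graphs.

Dranishnikov–Ferry–Weinberger [DFW] gave a uniformly contractible counterexample, but it does not have bounded geometry.

For groups, Gromov [Gro] and Osajda [Os] constructed examples containing expanders. Sapir [Sa] embedded such groups in fundamental groups of closed aspherical manifolds. These groups violate the Baum–Connes conjecture for specially chosen coefficients [HLS, WY]. The preprints [OA2] give finitely generated counterexamples with trivial coefficients, not known to be finitely presented.

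These results do not decide the coarse conjecture for the groups in question, because it does not pass to subspaces: $X\times\mathbb N$ satisfies it for every $X$. To my knowledge, no finitely generated group was known to violate it, and no expander was known to satisfy it.

Finally, following Roe, Druţu and Nowak conjectured that $\mu$ is not surjective for the warped cone of a measure-preserving Lipschitz action with spectral gap [DN, Conjecture 7.7]. This is the open question highlighted in [LVZ].

### New results

**Theorem A.**

1. *There is a group with a finite 2-dimensional classifying space whose coarse assembly map has uncountable cokernel in degree 0.*
2. *For every $d\ge4$ there is a closed smooth aspherical $d$-manifold $M$ such that the coarse assembly map of its universal cover $\widetilde M$ has uncountable cokernel in degree 0.*

The conjecture predicts that $K_0(C^*\widetilde M)$ is $\mathbb Z$ or $0$.

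**Theorem B.** *There is an expander sequence whose coarse disjoint union satisfies the coarse Baum–Connes conjecture. It can be taken to be a superexpander.*

**Theorem C.** *There is a finitely generated group $\Lambda\supset SL_2(\mathbb Z)$ of area-preserving bi-Lipschitz homeomorphisms of $\mathbb T^2$, acting with spectral gap, such that*
$$KX_*(\mathcal O_\Lambda\mathbb T^2)=0=K_*(C^*\mathcal O_\Lambda\mathbb T^2).$$
*Moreover, $\mu$ is an isomorphism for $\mathbb T^2\times B\subset\mathcal O_\Lambda\mathbb T^2$ for every closed $B\subset[1,\infty)$. This includes the sparse warped cone.*

Theorem A concerns surjectivity and does not contradict the Novikov conjecture. The action in Theorem C is not smooth, so it does not settle the version of the Druţu–Nowak conjecture for diffeomorphisms stated in [KSV].

Theorem A has two new ingredients. First, in a sparse graphical small cancellation group, a large neighbourhood of each relator graph retracts onto that graph, with very small Lipschitz constant near the boundary. This forces the Willett–Yu obstruction to survive in the group (§3).

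Second, we reach a finite classifying space using only amalgamations over subgroups that satisfy the Baum–Connes conjecture with coefficients. Such amalgamations preserve the obstruction. To achieve this, we apply Sapir's theorem to auxiliary amalgams of free groups, and never to the group containing the expander (§4).

## 2. Two injectivity lemmas

All metric spaces are proper. A map is *controlled* if for each $r$ there is $s$ such that points at distance at most $r$ have images at distance at most $s$. It is *coarse* if, in addition, preimages of bounded sets are bounded. The map $\mu$ is natural for coarse maps, and maps at bounded distance induce the same homomorphisms. Put
$$Q(X)=\operatorname{coker}\big(\mu\colon KX_0(X)\to K_0(C^*X)\big).$$

We use the following known facts.

**(F1)** Let $Y=A\cup B$ be *excisive*: for every $r$, the set $N_r(A)\cap N_r(B)$ lies in some $N_s(A\cap B)$. Then both theories have Mayer–Vietoris sequences, and $\mu$ commutes with them [HRY, FO].

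**(F2)** Both theories vanish on $X\times\mathbb N$ [HRY, R1].

**(F3)** The map $\mu$ is an isomorphism for bounded geometry spaces of finite asymptotic dimension [Y2].

**(F4)** Let $\Theta=\bigsqcup\Theta_n$ be the coarse disjoint union of an expander sequence with girth tending to infinity. For $I\subset\mathbb N$, let $p_I\in C^*\Theta$ be the sum of the projections onto the constant functions on $\Theta_n$, $n\in I$, tensored with a rank-one projection. If $I$ is infinite, then $[p_I]\neq0$ in $Q(\Theta)$ [WY, Theorem 6.1].

**Lemma 2.1.** *If $Y=A\cup B$ is excisive and $\mu$ is an isomorphism for $A\cap B$, then $Q(A)\oplus Q(B)\to Q(Y)$ is injective.*

*Proof.* Let $i,j$ be the inclusions, and suppose $i_*a+j_*b=\mu(y)$. Then $\mu(\partial y)=\partial\mu(y)=0$, so $\partial y=0$. Thus $y=i_*a'+j_*b'$ for some $a',b'$. The pair $(a-\mu a',\,b-\mu b')$ now comes from $K_0(C^*(A\cap B))$, all of which lies in the image of $\mu$. Hence $a$ and $b$ lie in the image of $\mu$. ∎

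It follows that **$Q(\Theta)$ is uncountable** in (F4). Indeed, suppose $I\setminus J$ is infinite. Let $A$ be the union of the $\Theta_n$ with $n\in I\setminus J$, let $B$ be the union of the others, and add $\Theta_1$ to both. By Lemma 2.1 and (F4), the class $[p_I]-[p_J]=[p_{I\setminus J}]-[p_{J\setminus I}]$ is nonzero in $Q(\Theta)$.

Call an amalgam $G_1*_CG_2$ of finitely generated groups *admissible* if $C$ satisfies the Baum–Connes conjecture with coefficients. The group $C$ need not be finitely generated. Countable free groups and Coxeter groups qualify, since they have the Haagerup property [BJS, HK]. Amalgams of two free groups also qualify [OO].

**Lemma 2.2.** *If $G=G_1*_CG_2$ is admissible, then $Q(G_1)\to Q(G)$ is injective.*

*Proof.* For a finitely generated group $H$, put $A_H=\ell^\infty(H,\mathcal K)$. The Roe algebra of $H$ is $A_H\rtimes_rH$, and $\mu$ identifies with the Baum–Connes assembly map with coefficients in $A_H$ [Y1, STY]. The inclusion $G_1\subset G$ induces the composite
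$$A_{G_1}\rtimes_rG_1\to A_G\rtimes_rG_1\to A_G\rtimes_rG,$$
where the first map is extension by zero.

Let $\mathsf P\to\mathbb C\to\mathsf N$ be the exact triangle in $KK^G$ given by the Dirac morphism of Meyer and Nest. For $H\le G$ and an $H$-algebra $A$, put
$$O_*(H,A)=K_*((\mathsf N\otimes A)\rtimes_rH).$$
The Dirac morphism restricts to a Dirac morphism for $H$ and induces the assembly map [MN, §§5 and 10]. So there is a long exact sequence
$$\cdots\to K_*^{\rm top}(H;A)\to K_*(A\rtimes_rH)\to O_*(H,A)\to\cdots.$$
The map to $O_*$ is natural in $A$ and compatible with inclusions of subgroups. For nonseparable $A$, take the direct limit over separable invariant subalgebras.

Thus $Q(G_1)$ and $Q(G)$ embed compatibly in $O_0(G_1,A_{G_1})$ and $O_0(G,A_G)$. It suffices to show that both maps
$$O_0(G_1,A_{G_1})\to O_0(G_1,A_G)\to O_0(G,A_G)$$
are injective.

The first is injective because $A_{G_1}$ is a $G_1$-equivariant direct summand of $A_G$. For the second, Pimsner's exact sequence [Pi], with coefficients $\mathsf N\otimes A_G$, contains
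$$O_0(C,A_G)\to O_0(G_1,A_G)\oplus O_0(G_2,A_G)\to O_0(G,A_G).$$
The first term vanishes by admissibility. ∎

## 3. A finitely generated counterexample

### 3.1 The group

Start with the Cayley graphs of $SL_2(\mathbb F_p)$ for the generators $\begin{pmatrix}1&2\\0&1\end{pmatrix}$ and $\begin{pmatrix}1&0\\2&1\end{pmatrix}$. They are expanders whose girth and diameter are both comparable to $\log p$ (Selberg and Margulis; see [Lu]). Take a computable subsequence $\Theta_n$ whose girths $g_n$ satisfy $1<\lfloor g_n/6\rfloor<\lfloor g_{n+1}/6\rfloor$.

By [Os, §2], these graphs have a computable reduced labelling over a finite alphabet that satisfies $C'(1/6)$. This means that the label of a path of length at least $g_n/6$ in $\Theta_n$ occurs on no other path in any of the graphs. Here paths do not backtrack.

We refine this labelling. Choose computably a root and a breadth-first spanning tree in each $\Theta_n$, and put $\beta_n=\lfloor g_n/10\rfloor$. Assign a *type* to each edge as follows.

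- A tree edge between depths $i$ and $i+1$ has type $\lfloor i/\beta_n\rfloor$.
- The other edges receive seven additional types, each forming a matching. A greedy colouring does this, since the degree is 4.

There are finitely many types in total, because $\operatorname{diam}\Theta_n/g_n$ is bounded. Replace each label by the pair (label, type). This preserves reducedness, computability and $C'(1/6)$. Write $S=\bigsqcup_jS_j$ for the new alphabet, partitioned by type.

Any subfamily of the graphs defines a group, with generators $S$ and with the labels of closed paths as relators. We use three standard results of graphical small cancellation theory [Ol; Gr, §2; GS, §2].

**(S1)** Each graph of the subfamily embeds isometrically in the Cayley graph.

**(S2)** The labels of free bases of the fundamental groups of the graphs give a presentation with aspherical presentation complex.

**(S3)** Every nonempty reduced word representing $1$ has a subword that labels more than half of a simple cycle in one of the graphs.

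By (S3), a finite subfamily defines a hyperbolic group. A hyperbolicity constant can be computed from its presentation [Pa].

We can therefore pass inductively to a computable subsequence, again denoted $\Theta_n$, with the following property. Let $\Gamma_{<n}$ be the group defined by $\Theta_1,\dots,\Theta_{n-1}$. Its geodesic triangles are $\delta_n$-slim for an integer $\delta_n\ge1$, and
$$\kappa_n:=12\delta_n+2,\qquad R_n:=n\kappa_n,\qquad g_n>1000R_n. \tag{1}$$
Let $\Gamma$ be the group defined by this whole subsequence.

**Lemma 3.1.** *Each $S_j$ freely generates a free subgroup of $\Gamma$. Moreover, there are $m\ge3$, types $j(1),\dots,j(m)$, and a computable aspherical presentation $\Gamma=\langle S\mid r_1,r_2,\dots\rangle$ in which*
$$r_s=u_{1,s}u_{2,s}\cdots u_{m,s},$$
*where $u_{i,s}$ is a possibly empty reduced word over $S_{j(i)}$.*

*Proof.* A nonbacktracking path in $\Theta_n$ whose edges all have the same type has length at most $2\beta_n\le g_n/5$. So (S3) gives the first claim.

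For the second, apply (S2) to the fundamental loops of the rooted spanning trees. Such a loop passes through the tree types in increasing order, crosses one non-tree edge, and returns through the tree types in decreasing order. Let $j(1),\dots,j(m)$ list the tree types in increasing order, then the seven other types, then the tree types in decreasing order. ∎

### 3.2 A retraction that varies slowly far from the graph

Fix $n$, and write $\delta,\kappa,R$ for the constants in (1). Fix a copy of $\Theta_n$ in the Cayley graph of $\Gamma$. For a vertex $x$, let $\operatorname{ht}(x)=d(x,\Theta_n)$ be its *height*, and let $\pi x$ be a nearest vertex of $\Theta_n$.

Let $A_n$ be the subgraph induced on the vertices of height at most $5R$. Call an edge of $A_n$ *light* if one of its endpoints has height greater than $3R$.

Let $\Theta_n'$ be obtained by subdividing every edge of $\Theta_n$ into $n$ edges, each given length 1. We also regard its vertices as points of the metric graph $\Theta_n$, so that $d_{\Theta_n'}=n\,d_{\Theta_n}$.

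**Lemma 3.2.** *There is a map $f_n$ from the vertices of $A_n$ to the vertices of $\Theta_n'$ such that:*

1. *$f_n$ is the identity on the vertices of $\Theta_n$;*
2. *$d_{\Theta_n}(f_nx,f_ny)\le4$ for every edge $xy$ of $A_n$;*
3. *$d_{\Theta_n'}(f_nx,f_ny)\le4$ for every light edge $xy$.*

*Proof.* **Step 1: the projection contracts.** Let $x,y\in A_n$ with $d(x,y)\le R$. We claim that
$$d(\pi x,\pi y)\le d(x,y)+\kappa,\qquad\text{and}\qquad d(\pi x,\pi y)\le\kappa\ \text{ if }\operatorname{ht}(x)>2R. \tag{2}$$

Take a geodesic quadrilateral $x,\pi x,\pi y,y$ with $[\pi x,\pi y]\subset\Theta_n$. Its perimeter is at most $22R<g_n/2$. By (S3), Dehn's algorithm reduces its label to the empty word using only $\Theta_1,\dots,\Theta_{n-1}$. It therefore lifts to a geodesic quadrilateral in $\Gamma_{<n}$, and so it is $2\delta$-slim.

Suppose a point of $[\pi x,\pi y]$ is within $2\delta$ of $[x,\pi x]$. Since $\pi x$ is a nearest point of $\Theta_n$, that point is within $4\delta$ of $\pi x$. The same holds for $y$.

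If $d(\pi x,\pi y)>\kappa$, the two points of $[\pi x,\pi y]$ at distance $4\delta+1$ from its ends must therefore be within $2\delta$ of $[x,y]$. This gives $d(\pi x,\pi y)\le d(x,y)+12\delta+2$ and $\operatorname{ht}(x)\le R+2\delta\le2R$. So (2) holds.

**Step 2: shortening the light edges.** Give light edges weight $1/n$ and all other edges of $A_n$ weight 1. Let $d'$ be the weighted path metric on $A_n$.

Cut any path in $A_n$ into segments of $R$ edges and a shorter remainder. A segment containing a light edge starts at height greater than $2R$. By (2), the projection $\pi$ moves by at most:

- $R+\kappa\le2R$ across a full segment without light edges;
- $\kappa=R/n$ across a full segment with a light edge;
- the weight of the remainder plus $\kappa$ across the remainder.

Hence
$$d(\pi x,\pi y)\le2d'(x,y)+\kappa\qquad(x,y\in A_n). \tag{3}$$

A path starting in $\Theta_n$ either has no light edges or has weight at least $3R\ge\kappa$. Consequently,
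$$d(a,b)\le3d'(a,b)\qquad\text{for vertices }a,b\in\Theta_n. \tag{4}$$

**Step 3: extending the identity.** We use a local form of the Lipschitz extension property of trees. For a vertex $x\in A_n$, define a function on the metric graph $\Theta_n$ by
$$U_x(z)=\max_a\big(d(z,a)-3d'(x,a)\big),$$
where $a$ ranges over the vertices of $\Theta_n$.

The term $a=\pi x$ is at least $d(z,\pi x)-15R$. By (3), a general term is at most
$$d(z,\pi x)-\tfrac12d(\pi x,a)+\tfrac32\kappa.$$
So only vertices $a$ within $33R$ of $\pi x$ contribute to the maximum.

By (1), the ball of radius $100R$ about $\pi x$ in $\Theta_n$ is an isometrically embedded tree. On a tree, the maximum of $d(\cdot,a)+\alpha$ and $d(\cdot,b)+\beta$ has the form $d(\cdot,c)+\gamma$ with $c\in[a,b]$. Indeed, either one function dominates, or $c$ is the point of $[a,b]$ where they agree. By induction, on this ball we have
$$U_x=d(\cdot,f(x))+c(x)$$
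for a constant $c(x)$ and a unique point $f(x)$ within $33R$ of $\pi x$.

If $x\in\Theta_n$, then (4) gives $U_x=d(\cdot,x)$. Thus $f(x)=x$.

Now let $xy$ be an edge of weight $w$. Then $|U_x-U_y|\le3w$. Also $d(\pi x,\pi y)\le2R$ by (2), so the formulas for $U_x$ and $U_y$ are both valid at $f(x)$ and at $f(y)$. Evaluating at these two points gives
$$d(f(x),f(y))\pm\big(c(x)-c(y)\big)\le3w.$$
Hence $d(f(x),f(y))\le3w$.

Let $f_n(x)$ be a vertex of $\Theta_n'$ nearest to $f(x)$. Rounding adds at most $1/n$ to distances in $\Theta_n$, and the three assertions follow. ∎

### 3.3 The obstruction survives in the group

Since $\Gamma$ is infinite, we can translate the copies of the $\Theta_n$ so that the $A_n$ are pairwise disjoint. The subspace $\Theta=\bigcup\Theta_n$ of the Cayley graph is then a coarse disjoint union.

**Proposition 3.3.** *The map $Q(\Theta)\to Q(\Gamma)$ is injective. In particular, $Q(\Gamma)$ is uncountable.*

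*Proof.* Take the disjoint union of the Cayley graph of $\Gamma$ and new copies of all the $\Theta_n'$. Identify each vertex $x\in A_n$ of height exactly $4R_n$ with $f_n(x)\in\Theta_n'$. The result is a connected, locally finite graph. Let $Y$ be its vertex set with the graph metric. The natural map $\Gamma\to Y$ is 1-Lipschitz and finite-to-one, hence coarse.

Let $Y_n\subset Y$ be the image of $A_n\sqcup\Theta_n'$. Height is well defined on $Y_n$ if we give $\Theta_n'$ height $4R_n$. The map $f_n$ and the identity of $\Theta_n'$ together define a map $\varphi_n\colon Y_n\to\Theta_n'$.

Let $Y^-$ consist of the vertices of height at most $4R_n$ in the various $Y_n$. Let $Z$ be the union of the vertex sets of the $\Theta_n'$, and put $Y^+=(Y\setminus Y^-)\cup Z$. Every path from $Y^-$ to $Y^+$ meets $Z=Y^-\cap Y^+$, so this decomposition is excisive.

A path of length less than $R_n$ starting in $Y^-\cap Y_n$ stays in $Y_n$. Along each of its edges, $\varphi_n$ moves by at most 4 in the metric of $\Theta_n$. Since $R_n\to\infty$ and each $Y_n$ is finite, the $\varphi_n$ define a coarse map $Y^-\to\Theta$. On vertices it is a left inverse of the natural map $\Theta\to Y^-$. Therefore $Q(\Theta)\to Q(Y^-)$ is injective.

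A path of length less than $R_n$ starting in $\Theta_n'$ uses only light edges and edges of $\Theta_n'$. Along each of them, $\varphi_n$ moves by at most 4 in the metric of $\Theta_n'$. Also $d_Y\le d_{\Theta_n'}$ on $\Theta_n'$. Hence $Z$, with the metric from $Y$, is coarsely equivalent to the coarse disjoint union of the $\Theta_n'$.

That union has bounded geometry and asymptotic dimension at most 1. Indeed, at any fixed scale, all but finitely many $\Theta_n'$ have a suitable two-coloured cover: take balls about the original vertices, and intervals of alternating colours along the subdivided edges.

By (F3) and Lemma 2.1, $Q(Y^-)\to Q(Y)$ is injective. So $Q(\Theta)\to Q(Y)$ is injective, and this map factors through $Q(\Gamma)$. ∎

## 4. Proof of Theorem A

We use two further results.

**Sapir's theorem** [Sa, Theorem 1.1]. A finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation.

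**Whitehead's theorem** [Ha, Theorem 1B.11]. A graph of aspherical CW complexes with $\pi_1$-injective attaching maps is aspherical. In particular, amalgamating two aspherical presentations along free subgroups, with one new relator for each basis element, gives an aspherical presentation.

### 4.1 Cutting the relators into triangles

Take the presentation in Lemma 3.1, and read the index $i$ modulo $m$. Let $D_i$ be the free group on new letters $a_i,b_i$. The elements
$$d_{i,s}=a_i^sb_ia_i^{-s}\qquad(s\ge1)$$
freely generate a subgroup of $D_i$. Define
$$V=\big\langle S,\ a_i,b_i\ (i\in\mathbb Z/m)\ \big|\ d_{i-1,s}\,u_{i,s}=d_{i,s}\quad(i\in\mathbb Z/m,\ s\ge1)\big\rangle.$$
Geometrically, each relator $r_s$ is an $m$-gon, and we have cut it into $m$ triangles along spokes labelled $d_{i,s}$. The triangles in position $i$ define the group
$$L_i=\big\langle S_{j(i)},a_{i-1},b_{i-1},a_i,b_i\ \big|\ d_{i-1,s}\,u_{i,s}=d_{i,s}\quad(s\ge1)\big\rangle.$$

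**Lemma 4.1.**

1. *$V$ is obtained from $\Gamma$ by finitely many admissible amalgams, and its displayed presentation is aspherical.*
2. *Each $L_i$ is an amalgam of two free groups, and its presentation is recursive and aspherical. The natural map $L_i\to V$ is injective.*

*Proof.* Fix any $i$. Start with $\Gamma*D_{i-1}$. For $k=i,i+1,\dots,i+m-2$ in turn, adjoin $D_k$ and the relations $d_{k-1,s}u_{k,s}=d_{k,s}$ for $s\ge1$.

In the group constructed so far, the left sides equal
$$d_{i-1,s}\,u_{i,s}\cdots u_{k,s}\in\Gamma*D_{i-1}.$$
The retraction onto $D_{i-1}$ sends these elements to the $d_{i-1,s}$, so they freely generate a free subgroup. Each step is therefore an amalgam over a free group. It is admissible and preserves asphericity.

At the end we have the relators $r_s$ and all the triangles except those in position $i-1$. Modulo the triangles already present, the missing triangle with index $s$ is conjugate to $r_s$. Replacing each $r_s$ by that triangle changes attaching maps only by homotopies. The homotopy type is unchanged, and the resulting presentation is that of $V$. This proves (1).

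The first step of this construction gives a subgroup $(\Gamma*D_{i-1})*_CD_i$ of $V$, where $C$ is freely generated by the elements $d_{i-1,s}u_{i,s}$. By Lemma 3.1, $F=\langle S_{j(i)}\rangle\le\Gamma$ is free on $S_{j(i)}$. Since $C\le F*D_{i-1}$, the normal form theorem for amalgams gives
$$L_i=(F*D_{i-1})*_CD_i\ \le\ (\Gamma*D_{i-1})*_CD_i\ \le\ V.$$

The presentation of $L_i$ is aspherical by Whitehead's theorem. It is recursive because $s$ can be read from a relator and $u_{i,s}$ is computable. ∎

### 4.2 A finite classifying space

The relators of $L_i$ are cyclically reduced, are not proper powers, and are distinct up to cyclic shift and inversion, as Sapir's conventions require. By his theorem, $L_i$ embeds in a group $E_i$ with a finite aspherical presentation. Put
$$G=\big(\cdots\big((V*_{L_1}E_1)*_{L_2}E_2\big)\cdots\big)*_{L_m}E_m.$$
These amalgams are admissible. By Lemmas 2.2 and 4.1, $Q(\Gamma)\to Q(G)$ is injective. So $Q(G)$ is uncountable.

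Write $P_V,P_{L_i},P_{E_i}$ for the presentation complexes. Realise each inclusion $L_i\le E_i$ by a cellular map $P_{L_i}\to P_{E_i}$, and attach its mapping cylinder to $P_V$ along $P_{L_i}$. By Whitehead's theorem, the result is a classifying space for $G$.

Every 2-cell of $P_V$ belongs to exactly one $P_{L_i}$. Hence the deformation retractions of $P_{L_i}\times[0,1]$ onto
$$\big(P_{L_i}^{(1)}\times[0,1]\big)\cup\big(P_{L_i}\times\{1\}\big)$$
fit together. They retract the classifying space onto
$$P_V^{(1)}\ \cup\ \bigcup_i\big(P_{L_i}^{(1)}\times[0,1]\big)\ \cup\ \bigcup_iP_{E_i}.$$
This is a finite 2-complex, which proves Theorem A(1).

### 4.3 A closed manifold

We use Davis's reflection trick [D1; D2, §11.1], as Sapir did, and check that it preserves the obstruction.

For $d\ge4$, thicken the finite 2-complex to a compact smooth $d$-manifold $N$ with handles of index at most 2. Choose a smooth flag triangulation of $\partial N$ and lift it to the boundary of the universal cover of $N$.

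Let $W$ be the right-angled Coxeter group of the lifted triangulation. It has one generating involution for each vertex, and adjacent generators commute. Davis's construction gives a closed smooth aspherical $d$-manifold $M$ whose fundamental group has finite index in $W\rtimes G$.

List the vertices of $\partial N$ as $v_1,\dots,v_q$. Let $W_k\le W$ be generated by the lifts of $v_1,\dots,v_k$, and put $G_k=W_k\rtimes G$. Thus $G_0=G$ and $G_q=W\rtimes G$.

Choose one lift $\tilde v_k$ of $v_k$. Let $C_k\le W_{k-1}$ be generated by its neighbours lying over $v_1,\dots,v_{k-1}$. This is a finitely generated Coxeter group. The group $G$ permutes the lifts of $v_k$ freely and transitively, and no two of them are adjacent. Therefore
$$G_k=\langle G_{k-1},s\mid s^2=1,\ [s,C_k]=1\rangle=G_{k-1}*_{C_k}(C_k\times\mathbb Z/2).$$

These amalgams are admissible, so $Q(G)$ embeds in $Q(W\rtimes G)$. The latter is isomorphic to $Q(\widetilde M)$ by coarse invariance. This proves Theorem A(2). ∎

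## 5. An expander that satisfies the conjecture

The next lemma is a form of coarse homotopy invariance [HPR]. Its use here is related to the vanishing of the Druţu–Nowak class proved in [KSV].

**Lemma 5.1.** *Let $B\subset[0,\infty)$ be closed, and let $\tau\colon X\to B$ and $\iota\colon B\to X$ be coarse maps with $\tau\iota=\mathrm{id}$. Suppose there are maps $h_j\colon X\to X$ for $j\ge0$, with $h_0=\mathrm{id}$ and $\tau h_j=\tau$, and a controlled function $J\colon B\to\mathbb N$, such that:*

1. *the $h_j$ are controlled uniformly in $j$;*
2. *$d(h_jx,h_{j+1}x)$ is bounded uniformly in $j$ and $x$;*
3. *$d(h_{J(\tau x)}x,\iota\tau x)$ is bounded uniformly in $x$.*

*Then $\tau$ induces isomorphisms in both theories, and $\mu$ is an isomorphism for $X$.*

*Proof.* Decompose $X\times\mathbb N$ into $Z=\{j\le J(\tau x)\}$ and $Z'=\{j\ge J(\tau x)\}$. Since $J\tau$ is controlled, this decomposition is excisive and $Z'$ is coarsely equivalent to $X\times\mathbb N$.

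By (F1) and (F2), the map $i_1\colon X\to Z$ given by $x\mapsto(x,J(\tau x))$ induces isomorphisms. The projection $Z\to X$ is a coarse left inverse of both $i_1$ and $i_0\colon x\mapsto(x,0)$. Hence $(i_0)_*=(i_1)_*$.

The map $H(x,j)=h_jx$ is controlled by (1) and (2). It is coarse on $Z$ because it preserves $\tau$. We have $Hi_0=\mathrm{id}$, and $Hi_1$ is at bounded distance from $\iota\tau$. Thus $\tau_*$ and $\iota_*$ are inverse to each other. Finally, (F3) applies to $B$. ∎

**Proof of Theorem B.** Let $X_i$ be the Cayley graph of $SL_3(\mathbb Z/2^i)$ for the elementary matrices, with $X_0$ a point. Form $T_n$ from $X_0\sqcup\dots\sqcup X_n$ by joining each vertex of $X_{i+1}$ to its reduction in $X_i$, which we call its *parent*. Every vertex outside $X_n$ has 168 or 256 children, so the degrees are uniformly bounded.

We first prove expansion. Let $E$ be a uniformly convex Banach space and $f\colon T_n\to E$. Let $\bar f$ be the mean of $f$ on $X_n$, and put $a_i=\|f-\bar f\|_{\ell^2(X_i;E)}$. Write $\|\nabla f\|$ for the $\ell^2$-norm of the differences of $f$ along all edges of $T_n$.

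The $X_i$ are superexpanders by Oppenheim's theorem [Op]; for Hilbert spaces, property (T) suffices. So $a_n\le C_E\|\nabla f\|$, with $C_E$ independent of $n$.

Let $e_i$ be the $\ell^2$-norm of the differences along edges between $X_i$ and $X_{i+1}$. Each vertex of $X_i$ has at least four children, so $2a_i\le a_{i+1}+e_i$. For $\alpha=(\sum_{i<n}a_i^2)^{1/2}$, this gives $2\alpha\le\alpha+a_n+\|\nabla f\|$. Hence
$$\|f-\bar f\|_{\ell^2(T_n;E)}\le\alpha+a_n\le(2C_E+1)\|\nabla f\|.$$
Thus $(T_n)$ is a superexpander.

Now let $X=\bigsqcup T_n$ be the coarse disjoint union, and let $B=\{n^2:n\ge1\}$. Let $\tau$ send $T_n$ to $n^2$, and let $\iota(n^2)$ be the root $X_0\subset T_n$.

The parent map, extended to fix the root, is 1-Lipschitz on each $T_n$ and moves points by at most 1. Its $n$-th iterate sends $T_n$ to the root. Lemma 5.1 applies with $h_j$ the $j$-th iterate and $J(n^2)=n$. ∎

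## 6. A warped cone that satisfies the conjecture

Let a finitely generated group $\Lambda$ act on a closed Riemannian manifold $(M,g)$. The *warped cone* $\mathcal O_\Lambda M$ is $M\times[1,\infty)$ with the largest metric satisfying two conditions [R2]. It is at most the metric of $t^2g+dt^2$, and $d((x,t),(\gamma x,t))\le1$ for each generator $\gamma$.

On $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, write $|x|$ for the sup-norm distance from $x$ to $0$. We will build the contraction of §5 into the orbits of an action.

### 6.1 The action

Put $\phi(r)=\max(0,\min(r-1,1,4-r))$. For $c\in\mathbb Z^2$, let $\sigma_c$ move each square curve $\|x-c\|_\infty=r$ counterclockwise along itself through arc length $\phi(r)$.

For example, if $c=0$ and $x$ lies on the right side of its square, its image is
$$(x_1,\ x_2+\phi(x_1))\qquad\text{or}\qquad(2x_1-x_2-\phi(x_1),\ x_1),$$
the second formula applying when $x$ passes the corner.

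Thus $\sigma_c$ is an area-preserving piecewise linear homeomorphism supported in $\|x-c\|_\infty\le4$. It has finitely many pieces, each of the form $x\mapsto Ax+v$ with $A\in SL_2(\mathbb Z)$ and $v\in\mathbb Z^2$.

On $c+[2,3]\times[0,1]$, the map $\sigma_c$ is translation by $(0,1)$. By rotational symmetry, for every $x$ and every $e\in\{(\pm1,0),(0,\pm1)\}$, there is $c$ with $\|x-c\|_\infty\le3$ and $\sigma_cx=x+e$.

Set $\sigma_{c,j}(x)=2^{-j}\sigma_c(2^jx)$. For $j\ge9$ its support embeds in $\mathbb T^2$, and we regard it as a homeomorphism of $\mathbb T^2$. Let $\Lambda$ be generated by the following finitely many maps:

- a finite generating set of $SL_2(\mathbb Z)$;
- the maps $\sigma_{c,9}$, for $c\in\mathbb Z^2/2^9\mathbb Z^2$ with $2^9|2^{-9}c|\ge29$;
- the products $\prod_{j\ge10,\ j\equiv k\ (3)}\sigma_{c,j}$, for $k\in\{0,1,2\}$ and $29\le\|c\|_\infty\le131$.

In each product, the factors have disjoint supports, contained in the annuli $25\le2^j|x|\le135$. All generators therefore fix $0$, preserve area and are bi-Lipschitz. The action has spectral gap because the action of $SL_2(\mathbb Z)$ does [Ro].

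Define the *shells*
$$\Sigma_9=\{2^9|x|\ge32\},\qquad\Sigma_j=\{32\le2^j|x|\le128\}\quad(j\ge10).$$
They cover $\mathbb T^2\setminus\{0\}$. The construction gives two properties.

**(G1)** If $x\in\Sigma_j$ and $e\in\{(\pm1,0),(0,\pm1)\}$, then some generator sends $x$ to $x+2^{-j}e$.

**(G2)** For every generator $\gamma$ and point $x$, we have $\gamma x=Ax+v$. Here $A$ lies in a fixed finite subset of $SL_2(\mathbb Z)$, and $v\in2^{-i}\mathbb Z^2$ for some $i\ge0$ with $2^i|x|\le256$.

### 6.2 The contraction

Let $\rho(x,y)\in\mathbb N\cup\{\infty\}$ be the least word length of an element of $\Lambda$ sending $x$ to $y$. For $j\ge9$, let $q_jx$ be the unique point of $2^{-j}[32,33)^2$ congruent to $x$ modulo $2^{-j}\mathbb Z^2$.

**Lemma 6.1.** *We have $\rho(q_jx,q_{j+1}x)\le2^{18}$. Moreover, for each $R\in\mathbb N$ there is $C_R$ such that the following hold whenever $j\ge9$ and $2^j|x|,2^j|y|\in[2^{-R},2^R]$:*

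1. *$\rho(x,q_jx)\le C_R$;*
2. *if $x-y\in2^{-j-R}\mathbb Z^2$, then $\rho(x,y)\le C_R$.*

*Proof.* Suppose $x\in\Sigma_i$. The points of $\Sigma_i$ congruent to $x$ modulo $2^{-i}\mathbb Z^2$ form a connected grid. It has at most $2^{18}$ points and contains $q_ix$. By (G1), $\rho(x,q_ix)\le2^{18}$.

Since $q_jx\in\Sigma_{j+1}$ and $q_{j+1}q_j=q_{j+1}$, the first assertion follows.

In (1), the point $x$ lies in some $\Sigma_i$ with $|i-j|\le R+8$. Pass from $x$ to $q_ix$, and then through consecutive indices to $q_jx$.

For (2), apply (1) with $j+R$ and $2R$ in place of $j$ and $R$, and note that $q_{j+R}x=q_{j+R}y$. ∎

Define $h_j=\mathrm{id}$ for $j\le8$. For $j\ge9$, put
$$h_jx=\begin{cases}x,&2^j|x|<32,\\ q_jx,&2^j|x|\ge32.\end{cases}$$
Then $|h_jx|\le33\cdot2^{-j}$ for $j\ge9$.

Write $x\approx y$ when $\rho(x,y)$ is bounded by a constant independent of the points, of $j$, and of the level $t$. By Lemma 6.1(1), for $j\ge9$,
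$$h_jx\approx q_jx\quad\text{whenever $2^j|x|$ is bounded below by a fixed positive constant.} \tag{5}$$

**Proof of Theorem C.** We apply Lemma 5.1 to the maps $(x,t)\mapsto(h_jx,t)$, with
$$\tau(x,t)=t,\qquad\iota(t)=(0,t),\qquad J(t)=9+\lceil\log_2t\rceil.$$

Condition (3) holds because $t\,|h_{J(t)}x|\le33$.

For condition (2), the case $j=8$ follows from Lemma 6.1(1). Let $j\ge9$. If $2^j|x|<16$, both $h_j$ and $h_{j+1}$ fix $x$. Otherwise
$$h_jx\approx q_jx\approx q_{j+1}x=h_{j+1}x.$$

It remains to check condition (1), for $j\ge9$. Points at bounded distance in the warped cone are joined by boundedly many moves of the following three kinds. We show that each move is sent to a pair of points at uniformly bounded distance.

*Changing $t$ by at most 1.* This is immediate, since $h_j$ does not depend on $t$.

*Replacing $x$ by $y=\gamma x$ for a generator $\gamma$.* If $2^j|x|$ and $2^j|y|$ are both less than 32, then $h_j$ fixes both points. Otherwise both quantities are bounded below by a fixed positive constant, since $\gamma$ is bi-Lipschitz and fixes $0$.

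By (G2), we then have $y=Ax+v$ with $v\in2^{-j-R}\mathbb Z^2$, for a fixed $R$. Hence $q_jy-Aq_jx\in2^{-j-R}\mathbb Z^2$. Both $|q_jy|$ and $|Aq_jx|$ are comparable to $2^{-j}$. Since $A$ ranges over a finite subset of $\Lambda$, Lemma 6.1(2) and (5) give
$$h_jx\approx q_jx\approx Aq_jx\approx q_jy\approx h_jy.$$

*Replacing $x$ by $y=x+w$ at level $t$, where $\|w\|_\infty\le1/t$.* If $2^j>t$, then $t\,|h_jx-h_jy|\le66$. If $2^j|x|$ and $2^j|y|$ are both less than 32, then $h_j$ fixes both points.

In the remaining case, $\|w\|_\infty\le2^{-j}$ and $2^j|x|,2^j|y|\ge31$. Put $z=q_jx+w$. Then $t\,|z-q_jx|\le1$, $2^j|z|\in[31,34]$ and $q_jz=q_jy$. By Lemma 6.1(1) and (5),
$$h_jx\approx q_jx\qquad\text{and}\qquad z\approx q_jy\approx h_jy.$$
So $(h_jx,t)$ and $(h_jy,t)$ are at uniformly bounded distance.

All three conditions persist on $\mathbb T^2\times B$ with the restricted metric. By Lemma 5.1, its assembly map is an isomorphism, and both sides agree with those of $B$. For $B=[1,\infty)$, both sides vanish by (F2). ∎

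The warped cone depends only on the generating homeomorphisms. We may therefore regard this as an action of a free group, which has property A. So freeness of the action cannot be dropped from the non-surjectivity theorems of [Saw] and [LVZ].

## References

[BJS] M. Bożejko, T. Januszkiewicz, R. Spatzier, *Infinite Coxeter groups do not have Kazhdan's property*, J. Operator Theory 19 (1988).

[D1] M. Davis, *Groups generated by reflections and aspherical manifolds not covered by Euclidean space*, Ann. of Math. 117 (1983).

[D2] M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton, 2008.

[DFW] A. Dranishnikov, S. Ferry, S. Weinberger, *Large Riemannian manifolds which are flexible*, Ann. of Math. 157 (2003).

[DN] C. Druţu, P. Nowak, *Kazhdan projections, random walks and ergodic theorems*, J. reine angew. Math. 754 (2019).

[FO] T. Fukaya, S. Oguni, *The coarse Baum–Connes conjecture for relatively hyperbolic groups*, J. Topol. Anal. 4 (2012).

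[Gr] D. Gruber, *Groups with graphical C(6) and C(7) small cancellation presentations*, Trans. AMS 367 (2015).

[Gro] M. Gromov, *Random walk in random groups*, GAFA 13 (2003).

[GS] D. Gruber, A. Sisto, *Infinitely presented graphical small cancellation groups are acylindrically hyperbolic*, Ann. Inst. Fourier 68 (2018).

[Ha] A. Hatcher, *Algebraic Topology*, Cambridge, 2002.

[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[HLS] N. Higson, V. Lafforgue, G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, GAFA 12 (2002).

[HPR] N. Higson, E. Pedersen, J. Roe, *C\*-algebras and controlled topology*, K-Theory 11 (1997).

[HRY] N. Higson, J. Roe, G. Yu, *A coarse Mayer–Vietoris principle*, Math. Proc. Cambridge Philos. Soc. 114 (1993).

[KSV] C. Kitsios, T. Schick, F. Vigolo, *Coarse Baum–Connes and warped cones: failure of surjectivity in odd degree*, arXiv:2504.21811.

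[Lu] A. Lubotzky, *Discrete Groups, Expanding Graphs and Invariant Measures*, Birkhäuser, 1994.

[LVZ] K. Li, F. Vigolo, J. Zhang, *A Markovian and Roe-algebraic approach to asymptotic expansion in measure*, arXiv:2008.12572.

[MN] R. Meyer, R. Nest, *The Baum–Connes conjecture via localisation of categories*, Topology 45 (2006).

[OA1] OpenAI, *A counterexample to the coarse Novikov conjecture*, preprint, 2026.

[OA2] OpenAI, *A torsion-free counterexample to reduced Baum–Connes injectivity* and *An irrational-trace counterexample to reduced Baum–Connes*, preprints, 2026.

[Ol] Y. Ollivier, *On a small cancellation theorem of Gromov*, Bull. Belg. Math. Soc. 13 (2006).

[OO] H. Oyono-Oyono, *Baum–Connes conjecture and group actions on trees*, K-Theory 24 (2001).

[Op] I. Oppenheim, *Banach property (T) for $SL_n(\mathbb Z)$ and its applications*, Invent. Math. 234 (2023).

[Os] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).

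[Pa] P. Papasoglu, *An algorithm detecting hyperbolic groups*, DIMACS Ser. 25, AMS, 1996.

[Pi] M. Pimsner, *KK-groups of crossed products by groups acting on trees*, Invent. Math. 86 (1986).

[R1] J. Roe, *Index Theory, Coarse Geometry, and Topology of Manifolds*, CBMS 90, AMS, 1996.

[R2] J. Roe, *Warped cones and property A*, Geom. Topol. 9 (2005).

[Ro] J. Rosenblatt, *Uniqueness of invariant means for measure-preserving transformations*, Trans. AMS 265 (1981).

[Sa] M. Sapir, *A Higman embedding preserving asphericity*, J. Amer. Math. Soc. 27 (2014); arXiv:1103.3873.

[Saw] D. Sawicki, *Warped cones violating the coarse Baum–Connes conjecture*, preprint, 2017.

[STY] G. Skandalis, J.-L. Tu, G. Yu, *The coarse Baum–Connes conjecture and groupoids*, Topology 41 (2002).

[WY] R. Willett, G. Yu, *Higher index theory for certain expanders and Gromov monster groups, I*, Adv. Math. 229 (2012).

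[Y1] G. Yu, *Baum–Connes conjecture and coarse geometry*, K-Theory 9 (1995).

[Y2] G. Yu, *The Novikov conjecture for groups with finite asymptotic dimension*, Ann. of Math. 147 (1998).

[Y3] G. Yu, *The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space*, Invent. Math. 139 (2000).
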